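\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\rot}{\mathrm{rot}}

\begin{document}

\title[Lagrangian surfaces in dimension four]{On flexibility and rigidity of exact Lagrangian surfaces in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an existence h-principle for embedded Lagrangian surfaces. In a symplectic $4$-manifold containing the symplectization of an overtwisted ball, every formal Lagrangian embedding of zero area is formally isotopic to a Lagrangian embedding, with prescribed periods in the exact case. This determines which smooth isotopy classes in an overtwisted symplectization contain exact Lagrangians, both for closed surfaces and for cobordisms whose ends miss a common overtwisted disk. The statement fails if one assumes only an overtwisted negative end. We also show that, in any contact $3$-manifold, a Lagrangian cobordism from a stabilized knot is smoothly isotopic to an exact one. This gives exact caps of genus one for knots in the standard $\R^3$, answering a question of Lin.
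\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Definitions}
Let $(Y,\xi=\ker\alpha)$ be a connected contact $3$-manifold. We write its symplectization as $SY=((0,\infty)\times Y,d(s\alpha))$. A \emph{cobordism} from a Legendrian link $\Lambda_-$ to a Legendrian link $\Lambda_+$ is a properly embedded surface in $SY$ which, outside a compact set, consists of the cylinder over $\Lambda_-$ for small $s$ and the cylinder over $\Lambda_+$ for large $s$. It is \emph{exact Lagrangian} if $s\alpha$ restricts to an exact form on it. It is a \emph{filling} if $\Lambda_-=\emptyset$, a \emph{cap} if $\Lambda_+=\emptyset$, and an \emph{endocobordism} if $\Lambda_-=\Lambda_+$.

Let $(X,\omega)$ be a connected symplectic $4$-manifold and $\Sigma$ a surface, both without boundary. We allow $\Sigma$ to be non-compact, disconnected or non-orientable.

\begin{defn}
A \emph{formal Lagrangian embedding} is a proper embedding $f\colon\Sigma\to X$ with a homotopy of fiberwise injective bundle maps $\Psi_\tau\colon T\Sigma\to TX$ over $f$, such that $\Psi_0=df$ and $\Psi_1$ has Lagrangian image. It is \emph{genuine} on a subset if $\Psi_\tau=df$ near that subset for all $\tau$. A \emph{formal isotopy} is a path of such pairs. Formal Legendrian embeddings are defined in the same way.
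\end{defn}

\begin{defn}
An \emph{overtwisted tube} in $X$ is a properly and symplectically embedded copy of $((0,\infty)\times B,d(s\alpha))$, where $(B,\ker\alpha)$ is a closed $3$-ball with an overtwisted disk in its interior.
\end{defn}

The symplectization of an overtwisted manifold contains such a tube. So does the completion of any Weinstein cobordism whose handles are attached away from an overtwisted disk.

\subsection{Results}
Dimitroglou Rizell and Golovko \cite{DRG} showed that exact endocobordisms of fillable Legendrians are homologically rigid (see also \cite{CDGG}), while those of loose Legendrians are flexible. Their flexibility results rest on the h-principle of Eliashberg and Murphy \cite{EM1}, as does Murphy's construction of closed exact Lagrangians in symplectizations \cite{Mu}. That h-principle uses the Whitney trick and requires symplectic dimension at least six.

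In dimension four there are several constructions. Lin \cite{Li} found exact caps for sufficiently stabilized knots. Capovilla-Searle and Traynor \cite{CST} found non-orientable exact endocobordisms of stabilized knots. Dimitroglou Rizell \cite{DR1} found exact tori and Klein bottles in overtwisted symplectizations. The closest earlier work is his paper \cite{DR2}. It shows that a totally real concordance in a symplectization becomes Lagrangian once both ends are stabilized many times, and it deduces infinite families of knotted concordances and tori in overtwisted symplectizations.

\subsubsection{An h-principle for Lagrangian surfaces}
Our main result applies to all surfaces, and it changes neither the ends nor the smooth isotopy class.

\begin{thm}\label{main}
Suppose that $X$ contains an overtwisted tube $\mathcal T$. Let $f\colon\Sigma\to X$ be a formal Lagrangian embedding which, outside a compact set, is genuine and disjoint from $\mathcal T$. Assume that $[f^*\omega]=0$ in $H^2_c(\Sigma;\R)$.
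\begin{enumerate}
\item There is a compactly supported formal isotopy from $f$ to a Lagrangian embedding $f_1$.
\item Suppose that $\omega=d\lambda$, and let $\eta$ be a closed $1$-form on $\Sigma$ equal to $f^*\lambda$ outside a compact set. Then we can arrange that $f_1^*\lambda-\eta=dh$ with $h$ compactly supported.
\end{enumerate}
\end{thm}

The method of \cite{DR2} produces zigzags that run from a negative end to a positive end, so it does not apply directly to caps or closed surfaces. The main new step here is to reroute a single zigzag along a Lagrangian. This yields a Lagrangian \emph{disk} cap in the tube (Proposition~\ref{cap}), which lets us give any surface a temporary positive end.

\subsubsection{Flexibility phenomena for cobordisms}
For a smooth cobordism $\Sigma\subset SY$, let $e(\Sigma)$ be its normal Euler number relative to the contact framings of the ends. If $\Sigma$ is oriented, let $c(\Sigma)$ be the value on $\Sigma$ of $c_1(\xi)$, relative to the tangent vectors of $\Lambda_\pm$.

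\begin{cor}\label{cob}
Let $\Lambda_\pm\subset Y$ be Legendrian links, possibly empty, disjoint from a common overtwisted disk. A connected smooth cobordism $\Sigma$ from $\Lambda_-$ to $\Lambda_+$ is isotopic with compact support to an exact Lagrangian if and only if $\chi(\Sigma)+e(\Sigma)=0$ and, when $\Sigma$ is orientable, $c(\Sigma)=0$.
\end{cor}

\begin{remark}
For oriented cobordisms between knots in an overtwisted $S^3$, the conditions read $\tb(\Lambda_+)-\tb(\Lambda_-)=-\chi(\Sigma)$ and $\rot(\Lambda_+)=\rot(\Lambda_-)$. Thus every oriented smooth self-concordance of a knot with overtwisted complement is realized by an exact endocobordism. Likewise, every embedded torus in this symplectization is isotopic to an exact Lagrangian, and every smooth slice disk is realized both as a filling and as a cap.
\end{remark}

\begin{cor}\label{wein}
Suppose that $(X,d\lambda)$ contains an overtwisted tube. Let $(W,\lambda_W)$ be a $4$-dimensional Weinstein domain, and let $\varphi\colon W\to X$ be an embedding such that $\varphi^*d\lambda$ is homotopic to $d\lambda_W$ through non-degenerate $2$-forms. Then $\varphi$ is isotopic to an embedding $\psi$ for which $\psi^*\lambda-\epsilon\lambda_W$ is exact for some $\epsilon>0$.
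\end{cor}

\subsubsection{Rigidity phenomena for caps}
In higher dimensions a loose negative end is enough for the h-principle \cite{EM1}. In dimension four even an overtwisted negative end is not enough, so the tube in Theorem~\ref{main} cannot be replaced by its lower half. This follows from a theorem of Mrowka and Rollin \cite{MR}, used in the same way as in \cite{EM2}.

\begin{prop}\label{rigid}
Let $X$ be the completed trace of a Legendrian surgery that turns a closed overtwisted manifold $Y_-$ into a Stein fillable manifold $Y_+$. Then some Legendrian link in $Y_-$ with overtwisted complement has disjoint formal Lagrangian disk caps in $X$, each of zero area, that are not smoothly isotopic to Lagrangian caps.
\end{prop}

For example, $Y_+$ may be the standard sphere and $Y_-$ the result of contact $(+1)$-surgery on a stabilized knot.

\subsubsection{Exactness and stabilized knots}
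Rerouting does not use overtwistedness, and it has consequences in the standard contact $\R^3$.

\begin{thm}\label{exact}
Let $Y$ be any contact $3$-manifold. Let $L\subset SY$ be a connected Lagrangian cobordism, not necessarily orientable, from a stabilized knot to a knot or to the empty set. Then $L$ is smoothly isotopic, with compact support, to an exact Lagrangian cobordism.
\end{thm}

One stabilization of either sign suffices. Lin's caps have genus at least two, and he asked whether genus one occurs \cite[Question 1]{Li}. Genus zero is excluded by the slice Thurston--Bennequin inequality.

\begin{cor}\label{genusone}
There is a Legendrian knot in the standard $\R^3$ with an orientable exact Lagrangian cap of genus one.
\end{cor}

\section{Lagrangians with zigzags}

\subsection{Fronts and staircases}
Near a Legendrian arc, choose coordinates in which $\alpha=dz-y\,dx$ and the arc is the $x$-axis. Setting $(p_x,p_s)=(sy,z)$ identifies the symplectization of this chart with a subset of $T^*(\R\times(0,\infty))$, with symplectic form $dx\wedge dp_x+ds\wedge dp_s$. We write a Legendrian curve as a multivalued function $z=w(x)$, with $y=w'(x)$. The cylinder over it is then the graph of $d(sw)$.

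\begin{lem}\label{graph}
Let $w$ be an embedded Legendrian curve, $F(x,\sigma)$ a smooth function, and $a(\sigma)$ a function with $aa'>0$. Then the graph of $d(F+aw)$ is an embedded Lagrangian. A smooth isotopy of the curve induces a smooth isotopy of this surface.
\end{lem}
\begin{proof}
The Liouville form is exact on the graph. The slice at each $\sigma$ is the image of the curve under the diffeomorphism
\[(x,y,z)\mapsto(x,p_x,p_\sigma)=(x,\,F_x+ay,\,F_\sigma+a'z).\qedhere\]
\end{proof}

A \emph{staircase} $\zeta$ with $k$ steps over an interval $I$ is the following Legendrian arc. Its projection to the $(x,y)$-plane follows the $x$-axis, rises as a graph to the upper half of a fixed ellipse over $I$ centered on the axis, runs $k$ times clockwise around the ellipse, and returns to the axis as a graph. The function $z=\int y\,dx$ increases strictly along this excursion. Divide $y$ and $z$ by the total increase. Then $\zeta=0$ to the left of $I$, $\zeta=1$ to the right of $I$, and
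\[0\le\zeta\le1,\qquad |\zeta'|\le C_I/k.\]
The front has $k$ zigzags of the same sign and no crossings.

Parametrize the staircase by $u$, with $x(u)=u$ away from the ellipse. Replacing $x(u)$ by $(1-\tau)x(u)+\tau u$, with $y$ and $z$ unchanged, is a smooth isotopy to a graph over the $x$-axis. We call this \emph{straightening}.

Fix a one-step staircase $\zeta$ over a subinterval of $(0,1)$ and a smooth function $g$ equal to $\zeta$ outside that subinterval. Put $w_0=g-\zeta$. The fronts $\pm w_0$ are the two stabilizations of the $x$-axis. Straightening followed by linear interpolation takes them smoothly to the axis.

We also use the fact that the trace of a sufficiently slow Legendrian isotopy can be perturbed, by a $C^1$-small isotopy, to a Lagrangian concordance with the same ends \cite{Ch}. We call this concordance its \emph{Lagrangian trace}.

\subsection{Approximating a strip}
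The next statement is a version of the approximation theorem of \cite{DR2} for an arbitrary ambient manifold. We give a direct proof.

Let $L\subset X$ be a properly embedded surface, and let $Q=[0,1]\times(0,\infty)\subset L$ be a strip with coordinates $(x,s)$. Assume that, for $s\le1$ and for $s\ge2$, a neighborhood of $Q$ is a piece of a symplectization with coordinate $s$, in which $L$ is cylindrical over a Legendrian arc.

\begin{prop}\label{strip}
Suppose that $Q$ is totally real for a compatible almost complex structure $J$, that it is Lagrangian outside a compact subset of $(0,1)\times(1,2)$, and that $\int_Q\omega=0$. Then, for some $N$, the strip is isotopic to a Lagrangian strip whose two end arcs have each been stabilized $N$ times with each sign. The isotopy is fixed near $x=0,1$, is cylindrical for small and large $s$, and takes place in any prescribed neighborhood of $Q$ with cylindrical ends.
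\end{prop}

\begin{proof}
We first put a neighborhood of $Q$ in normal form. Let $e_1,e_2$ be an orthonormal basis of a tangent plane of $Q$. Then $t=\omega(e_1,e_2)$ satisfies $|t|<1$. Put $\mu=-t/(1+\sqrt{1-t^2})$. The plane spanned by $Je_1+\mu e_2$ and $Je_2-\mu e_1$ is independent of the basis and transverse to $Q$. It is Lagrangian because $t+2\mu+t\mu^2=0$. The Lagrangian complements of a Lagrangian plane form an affine space, so we can match this plane field with the cotangent fibers at the two ends.

Since $\int_Q\omega=0$, there is a form $\beta=\beta_1dx+\beta_2ds$, compactly supported in $(0,1)\times(1,2)$, whose graph in $T^*Q$ inherits the $2$-form $\omega|_Q$. The form $\omega$ identifies our Lagrangian complement with $T^*Q$. This gives a symplectic isomorphism between $TX|_Q$ and the tangent bundle of $T^*Q$ along the graph. By Weinstein's neighborhood theorem, applied relative to the ends, we may identify $Q$ with the graph of $\beta$ inside
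\[\mathcal U=\{|p_x-\beta_1|<\rho s,\ |p_s-\beta_2|<\rho\}\subset X\]
for some small $\rho>0$, with $\mathcal U\cap L=Q$.

Put $m(x)=\int_0^\infty\beta_2\,ds$. Choose $\chi(s)$ equal to $0$ for $s\le2$ and to $1$ for large $s$, with $|m\chi'|<\rho/2$. Define
\[F=\int_0^x\beta_1\,dx,\qquad E=\int_0^s\beta_2\,ds-m\chi-F.\]
Both functions vanish for small $s$, for large $s$, and near $x=0$. Near $x=1$ they are independent of $x$ and $E+F=0$. Moreover,
\[F_x=\beta_1,\qquad |F_s+E_s-\beta_2|<\rho/2.\]

Fix $\kappa>\max|E_{xs}|$ and an integer $n>8\kappa/\rho$. Put $x_i=i/n$ and
\[a_i(s)=\kappa s/n+E(x_i,s)-E(x_{i-1},s).\]
Then $0<a_i'<2\kappa/n$ and $0<a_i<2\kappa s/n$. Choose $k$-step staircases $\zeta_i^\pm$ over two disjoint closed subintervals of $(x_{i-1},x_i)$, and set
\[G=F+\sum_{i=1}^n\Big(a_i\zeta_i^+-\frac{\kappa s}{n}\zeta_i^-\Big).\]
By Lemma~\ref{graph}, the graph of $dG$ is an embedded Lagrangian. Over $[x_{i-1},x_i]$ we have
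\[G=F+E(x_{i-1},s)+a_i\zeta_i^+-\frac{\kappa s}{n}\zeta_i^-.\]
Hence $|G_s-F_s-E_s|\le4\kappa/n<\rho/2$ and $|G_x-\beta_1|\le Cs/k$, with $C$ independent of $k$. For large $k$ the graph lies in $\mathcal U$.

Near $x=0,1$ we have $G=0$. For small and large $s$ we have $G=s\frac{\kappa}{n}\sum_i(\zeta_i^+-\zeta_i^-)$, which gives the stated ends with $N=nk$. Straightening the staircases preserves the estimates and turns the surface into a section of $\mathcal U$. This section is linearly isotopic to $\beta$. Both isotopies are cylindrical at the ends.
\end{proof}

\subsection{Rerouting a zigzag}\label{sec:route}
Let $L\subset SY$ be a Lagrangian cobordism which is cylindrical over $\Lambda$ for $s\le1$. Any range $s\le s_0$ reduces to this one after rescaling $\alpha$. Suppose that, in a Darboux box $V$ with $0\le x\le1$, the link $\Lambda$ is the front $\pm\delta w_0$, where $\delta$ is small compared with the size of $V$.

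Let $\Lambda^\circ$ be the link with this zigzag removed. Let $L^\circ$ be obtained from $L$ by removing the zigzag for $s\le1/2$ and interpolating by straightening. It is Lagrangian outside $[1/2,1]\times V$. A \emph{route} is an embedded strip $[0,1]\times(0,T]\subset L^\circ$, with coordinates $(x,\sigma)$, such that:
\begin{itemize}
\item for small $\sigma$ it is cylindrical over an arc of $\Lambda^\circ\setminus V$, with $\sigma=s$;
\item the part $\sigma\ge T-1/4$ is $[1/4,1/2]\times(\Lambda^\circ\cap V)$, with $\sigma-s$ constant, and the rest avoids $[1/4,1]\times V$.
\end{itemize}
Thus a route comes up from a negative end, travels along the surface, descends beside $V$, and turns upward to meet the zigzag from below.

\begin{lem}\label{route}
A route determines a Lagrangian cobordism $L'$ whose negative end is $\Lambda^\circ$ with one zigzag added where the route starts. It is isotopic to $L$ through cobordisms whose ends move only by straightening zigzags. The periods of $s\alpha$ on $L'$ and $L$ agree.
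\end{lem}
\begin{proof}
Choose a Weinstein neighborhood of the route that extends the cylindrical coordinates at its start and on its final part. Fix any function $b(\sigma)$ with $b'>0$ and $b=\sigma$ near $0$. For small $\epsilon>0$, choose $a(\sigma)$ with $a'>0$ such that $a=\epsilon b$ for $\sigma\le T-1/4$, $a=\delta s$ near $\sigma=T$, and $a'\le3\delta$ in between. Replace the route by the graph of $d(\pm aw_0)$, and restore $L$ in $[1/2,1]\times V$.

The final part of the graph lies over $V$ because $\delta$ is small. The rest lies in the Weinstein neighborhood because $\epsilon$ is small. Lemma~\ref{graph} shows that the result is an embedded Lagrangian, and straightening gives the isotopy. The periods agree because $aw_0$ vanishes along both sides of the route.
\end{proof}

\section{Legendrians in overtwisted manifolds}

We use the following known h-principle. It comes from the relative parametric classification of overtwisted structures \cite{El,BEM} together with Gray's theorem, so $Y$ need not be closed.

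\begin{thm}[\cite{Dy,CC,CP}]\label{loose}
Let $\Delta$ be an overtwisted disk in $Y$. The space of Legendrian embeddings of a compact $1$-manifold into $Y\setminus\Delta$, fixed near the boundary, is weakly homotopy equivalent by inclusion to the space of formal ones.
\end{thm}

We need two standard consequences.
\begin{itemize}
\item[(L1)] If $Y$ is a ball, oriented Legendrian unknots in $Y\setminus\Delta$ are classified by $(\tb,\rot)$, and every pair with odd sum occurs.
\item[(L2)] A Legendrian arc in $Y\setminus\Delta$ can be replaced by a smoothly isotopic one, with the same ends, so that $\tb$ increases by $2N$ and $\rot$ is unchanged.
\end{itemize}

\subsection{A Lagrangian disk cap}
Let $B$ be a ball. Call a disk cap or a disk filling in $(0,\infty)\times B$ \emph{trivial} if, up to compactly supported isotopy, it is obtained from an embedded disk in $B$ by pushing the interior in the $s$-direction and extending the boundary cylindrically. Spanning disks of an unknot in a ball are unique up to isotopy. Hence two trivial caps, or two trivial fillings, with the same end are isotopic. By isotopy extension, appending the trace of a smooth isotopy of the end preserves triviality.

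The standard Legendrian unknot in a Darboux ball has a trivial Lagrangian filling in the symplectization of that ball \cite{EHK}.

\begin{prop}\label{cap}
An overtwisted ball $B$ contains a Legendrian unknot $U_+$ with overtwisted complement, $\tb=1$ and $\rot=0$, which has a trivial Lagrangian disk cap in $(0,\infty)\times B$.
\end{prop}
\begin{proof}
Changing $\alpha$ only reparametrizes the symplectization. We may therefore assume that $\alpha=\cos r\,dz+r\sin r\,d\theta$ near the disk $\{r\le\pi,z=0\}$. For $z_1<z_2$ close to $0$, put $\Delta_i=\{r\le\pi,z=z_i\}$ and $K_i=\partial\Delta_i$. These knots have $\tb=0$, and we orient them in parallel so that $\rot=1$. Choose disjoint ball neighborhoods $B_i$ of $\Delta_i$. Each $B_i\setminus K_i$ contains a parallel overtwisted disk $\Delta_i'$.

Let $\gamma$ be an embedded curve in the $(s,z)$-plane that rises along $z=z_1$, turns over once, and descends along $z=z_2$. Since $\alpha=-dz$ along $r=\pi$, the annulus
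\[A=\{r=\pi,\ (s,z)\in\gamma\}\]
is a Lagrangian cap of $K_1\cup K_2$; compare \cite{Mo,DR1}.

By (L1), there is an unknot $U_+\subset B_2\setminus\Delta_2'$ with invariants $(1,0)$, and its positive stabilization is Legendrian isotopic to $K_2$ in $B_2$. Append the Lagrangian trace to $A$. Now apply Lemma~\ref{route} to this zigzag, using a route that starts at the end $K_1$ and passes over the top of $A$. We obtain a Lagrangian annulus whose negative ends are $U_+$ and a stabilization $K_1'$ of $K_1$.

The two ends are homotopic in the annulus, so they have the same Maslov index. Hence $\rot(K_1')=0$, while $\tb(K_1')=-1$. By (L1), $K_1'$ is isotopic in $B_1$ to a standard unknot. Fill this end by the Lagrangian trace and the standard filling. The result is a Lagrangian disk cap of $U_+$.

After straightening the zigzags, the cap consists of a trace at the remaining end, the annulus $A$, and a trivial filling of $K_1$ over $B_1$. We may take that filling to be the pushed disk $\Delta_1$. Its union with $A$ is then obtained by pushing the embedded disk $\Delta_1\cup\{r=\pi,\ z_1\le z\le z_2\}$. So the cap is trivial.
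\end{proof}

\subsection{Proof of Theorem~\ref{main}}
For a fixed embedding, formal Lagrangian structures are sections of a bundle with fiber
\[\mathcal F\simeq\operatorname{hofib}\big(U(2)\to V_2(\R^4)\big).\]
This fiber is connected, since the Stiefel manifold $V_2(\R^4)$ is simply connected.

After shrinking $B$ slightly, the tube is a tubular neighborhood of a properly embedded line. By general position we can push $f$ off it. Only finitely many components of $\Sigma$ need to be changed, and $B$ contains any finite number of disjoint overtwisted balls. We give each such component its own tube and treat the components in turn, deleting the other components and their tubes from $X$. This keeps $X$ connected. So assume that $\Sigma$ is connected.

\subsubsection*{Step 1: a standard piece in the tube}
Let $U_+$ and its cap $P_+$ be given by Proposition~\ref{cap}. Choose a small standard unknot $U_-$ that shares an arc with $U_+$, and let $P_-$ be its standard filling. Join a small ball about a point of this arc to a neighborhood of an overtwisted disk $\Delta\subset B\setminus(U_+\cup U_-)$. This gives a ball $B'\supset\Delta$ that meets both $U_+$ and $U_-$ in the same unknotted arc $\ell$.

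Rescale $s$ on each of $P_\pm$ so that $P_-$ is cylindrical for $s\ge1/2$ and $P_+$ for $s\le3$. Put
\begin{align*}
R&=\big((0,1]\times B\big)\cup\big([1,2]\times B'\big)\cup\big([2,\infty)\times B\big),\\
M&=\big(P_-\cap\{s\le1\}\big)\cup\big([1,2]\times\ell\big)\cup\big(P_+\cap\{s\ge2\}\big).
\end{align*}
Truncate $R$ at a very small and a very large value of $s$. The result is a $4$-ball, and $M$ is an unknotted disk in it because $P_\pm$ are trivial. By the disk theorem, a compactly supported ambient isotopy carries a small standard ball pair at a point of $f(\Sigma)$ onto this pair. We then push the surface off the two remaining half-tubes by general position. Thus we may assume that
\begin{equation}\label{position}
f(\Sigma)\cap R=M.
\end{equation}
Doing this for a slightly larger region makes $f$ Lagrangian near $M$. Since $M$ is a disk and $\mathcal F$ is connected, we may assume that $f$ is genuine there. We regard $M$ as a subset of $\Sigma$.

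\subsubsection*{Step 2: reduction to a disk}
For part (1), choose a primitive $\lambda$ of $\omega$ near $f(\Sigma)$ with $f^*\lambda$ compactly supported, and put $\eta=0$. For part (2), use the given $\lambda$ and $\eta$. Adding the differential of a compactly supported function to $\eta$, we arrange that $\eta=f^*\lambda$ near $M$.

Choose a compact connected subsurface containing $M$ in its interior, such that $f$ is genuine and $f^*\lambda=\eta$ near the closure of its complement. Remove a small neighborhood of $M$, and cut the remainder into a disk by disjoint proper arcs $e_j$. Adding small coils to $f(e_j)$, by an ambient isotopy in a small ball, changes $\int_{e_j}f^*\lambda$ by any desired amount. We make this integral equal to $\int_{e_j}\eta$.

Next we make $f$ genuine near $e_j$ without moving $f(e_j)$. The group $\R_+\times U(2)$ acts transitively on nonzero vectors and preserves Lagrangian planes. So, after a homotopy, $\Psi_\tau=df$ on $Te_j$ for all $\tau$. The path $\Psi_\tau|_{e_j}$ is then realized by turning the surface about $f(e_j)$. The tangent planes along $e_j$ are now Lagrangian, and a $C^1$-small isotopy makes the surface Lagrangian nearby.

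Consequently there is a disk $Q_0$, disjoint from $M$, outside whose interior $f$ is genuine and $f^*\lambda-\eta=dh$ with $h$ compactly supported. By Stokes' theorem, $\int_{Q_0}f^*\omega=0$.

Gromov's h-principle for totally real embeddings says that a formally totally real embedding becomes totally real after a $C^0$-small isotopy, fixed where it is already genuine \cite{Gr}, \cite[Chapter 19]{EMi}. We apply it to $Q_0$. All of these changes preserve \eqref{position}.

Fix a disk $D\subset\Sigma$ containing $M\cup Q_0$ in its interior. Every further change of $f$ will be supported in the interior of $D$. Therefore, once the embedding is Lagrangian, $h$ extends over $D$ and part (2) follows.

\subsubsection*{Step 3: the Lagrangian embedding}
Open up the two disks $P_\pm$ to obtain the embedded surface
\[L_0=(f(\Sigma)\setminus M)\cup\big((0,1]\times U_-\big)\cup\big([1,2]\times\ell\big)\cup\big([2,\infty)\times U_+\big).\]
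It meets $(0,\infty)\times B'$ exactly in $(0,\infty)\times\ell$. In the part of $L_0$ corresponding to $D$, choose a strip $Q$ that runs from the end $U_-$ to the end $U_+$, contains $Q_0$ in its interior, and avoids $(0,\infty)\times B'$. Proposition~\ref{strip} makes the surface Lagrangian, at the cost of stabilizing both $U_\pm$ $N$ times with each sign.

By (L2), choose an arc $\ell'\subset B'\setminus\Delta$ whose $\tb$ exceeds that of $\ell$ by $2N$. Replace $(0,\infty)\times\ell$ by $(0,\infty)\times\ell'$. We obtain an embedded Lagrangian $L_1$ whose two ends in the tube are unknots $U_\pm'\subset B\setminus\Delta$ with the same invariants as $U_\pm$.

By (L1), $U_\pm'$ is Legendrian isotopic to $U_\pm$ in $B$. Cut $L_1$ far out in its cylindrical ends, attach the two Lagrangian traces, and close up with rescaled copies of $P_\pm$. This uses the infinite length of the tube in both directions. Call the resulting Lagrangian $L_2$.

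The surface $L_1$ is isotopic to $L_0$ through surfaces with cylindrical ends in the tube. So $L_2$ is isotopic to $L_0$ closed up by the disks $P_\pm$ with some smooth traces appended. Those disks are trivial, hence isotopic to $P_\pm$. It follows that $L_2=f_1(\Sigma)$ for an embedding $f_1$ joined to $f$ by an isotopy supported in $D$.

\subsubsection*{Step 4: the formal class}
Carry the formal structure along this isotopy. It agrees with the genuine structure of $f_1$ outside $D$, so the two differ by an element of $\pi_2(\mathcal F)$. We may concentrate this difference in a small disk in a cylindrical part $[s_0,s_1]\times U_-$ of the rescaled $P_-$.

Formal Legendrian structures on a fixed knot are sections of a bundle with fiber $\mathcal F'=\operatorname{hofib}(U(1)\to S^2)$. Adjoining the vector $\partial_s$ defines a map $\mathcal F'\to\mathcal F$. It is a weak equivalence, as one sees by comparing the fibrations
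\[U(1)\to U(2)\to S^3,\qquad S^2\to V_2(\R^4)\to S^3.\]
Our formal structure on the cylinder is therefore homotopic to the trace of a loop of formal Legendrian embeddings based at $U_-$. By Theorem~\ref{loose}, this loop is homotopic in $B\setminus\Delta$ to a loop of Legendrian embeddings. Lengthen the cylinder by moving the bottom of $P_-$ down, and replace it by the Lagrangian trace of that loop. The homotopy of loops provides the required formal isotopy. \qed

\subsection{Proof of Corollary~\ref{cob}}
For a Lagrangian, $J$ identifies the tangent and normal bundles, reversing orientation, so $e=-\chi$. An orientation of the Lagrangian trivializes the complex determinant, so $c=0$.

Conversely, the algebraic number of complex points of $\Sigma$ is $\chi+e$. In the oriented case the positive and negative ones contribute $(\chi+e\pm c)/2$. When these numbers vanish, the complex points cancel in pairs by isotopies supported near arcs; see \cite{Fo} for these results of Lai and of Eliashberg and Harlamov. The resulting totally real surface is formally Lagrangian, since $GL_2(\mathbb C)$ retracts onto $U(2)$. Apply Theorem~\ref{main}(2) with $\lambda=s\alpha$, $\eta=0$, and the tube over a neighborhood of the overtwisted disk. \qed

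\subsection{Proof of Corollary~\ref{wein}}
The conclusion is unchanged by Weinstein homotopy \cite{CE}. So we may assume that $W$ is obtained by attaching $2$-handles to a neighborhood $W_0$ of an isotropic graph. Since $W$ retracts to a $2$-complex, we can push $\varphi(W)$ off the tube.

The homotopy of forms gives a homotopy from $d\varphi$ to a symplectic bundle map. The argument of Step 2, with the isotropic neighborhood theorem, makes $\varphi$ exact symplectic near the graph and makes this homotopy constant there. Shrink $W_0$ into that neighborhood by the Liouville flow.

The open cores of the $2$-handles are now formal Lagrangian planes of zero area in $X\setminus\varphi(W_0)$, genuine outside a compact set. Theorem~\ref{main} makes them Lagrangian. By Weinstein's theorem and the uniqueness of tubular neighborhoods, a further isotopy makes $\varphi$ symplectic near the union of $W_0$ and the cores. The backward Liouville flow carries $W$ into this neighborhood. The resulting embedding is exact because $H^1(W;\R)\to H^1(W_0;\R)$ is injective. \qed

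\subsection{Proof of Proposition~\ref{rigid}}
Smoothly isotope the surgery link off an overtwisted disk. By Theorem~\ref{loose}, it is formally isotopic to a Legendrian link $\Lambda$ disjoint from that disk. The cores of the handles, together with the trace of this formal isotopy, are formal Lagrangian disk caps of $\Lambda$. They have zero area by Stokes' theorem.

Suppose that they were smoothly isotopic to Lagrangian caps $L$. After changing the Liouville form by an exact form, a neighborhood of the union of $L$ and the negative end is obtained by attaching Weinstein handles along $\Lambda$ \cite{CE}. Its positive boundary is overtwisted. Since $L$ is isotopic to the original cores, the complement of this neighborhood, truncated in the positive end, is diffeomorphic to $[0,1]\times Y_+$.

This product would be a Liouville cobordism with overtwisted negative boundary and fillable positive boundary. No such product cobordism exists, by \cite{MR}; see the formulation in \cite[Section 1]{EM2}. \qed

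\section{Stabilized Legendrians}

\subsection{Proof of Theorem~\ref{exact}}
We change the periods by rotating a stabilized circle. This rotation is the positive loop of Colin, Ferrand and Pushkar \cite{CFP}, which was used in \cite{DR1} to make tori exact in overtwisted symplectizations. Lemma~\ref{route} allows us to apply it to any non-separating two-sided circle in $L$, using only the zigzag at the negative end.

By inserting a Lagrangian trace followed by its reverse, we may assume that the negative end has the form of Section~\ref{sec:route}. The class $[s\alpha]\in H^1(L;\R)$ vanishes on the ends. It is therefore a real linear combination of classes dual to cooriented, embedded, non-separating circles. So it suffices to change it by an arbitrary nonzero multiple $\Phi$ of the class dual to one such circle $\Gamma\subset L\cap\{s>1\}$.

Choose a route that crosses $\Gamma$ exactly once. Extend the coordinates $(x,\sigma)$ of the route to an annulus $(\R/2\pi\Z)\times I$ about $\Gamma$. Choose a Weinstein neighborhood of the union, containing $\{|p_x|,|p_\sigma|<\rho\}$ over the annulus. Divide $I$ into consecutive intervals $I_1,I_2,I_3$. Fix a non-decreasing function $v$ on $I_2$, equal to $0$ near the left end and to $1$ near the right end. We treat the zigzag $w_0$; for $-w_0$, change the signs of all the generating functions below.

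For $d>0$, consider the $2\pi$-periodic front made of segments
\[(2\pi j,0)\longrightarrow(2\pi(j+1)+d,\ 2\pi+d)\longrightarrow(2\pi(j+1),0),\qquad j\in\Z,\]
with the corners rounded to cusps. It is a sheared sawtooth, so it has no crossings. Its segments have slopes $1$ and $1+2\pi/d$. Varying $d$ gives a Legendrian isotopy in $J^1(\R/2\pi\Z)$. For small $d$ the front is a graph with one downward zigzag, hence isotopic to $w_0$. Taking $d$ large, we obtain a curve $w_1$, Legendrian isotopic to $w_0$, with
\begin{equation}\label{slope}
2|\Phi|\cdot\max v'\cdot\max|w_1'-1|<\rho/2.
\end{equation}

Over $I_1$, let $w(\cdot,\sigma)$ run through this isotopy from $w_0$ to $w_1$, stationary near the endpoints. Over $I_3$, let it run backward. On these two intervals use the graph of $d(\epsilon bw)$. Up to a fiberwise linear map, its slices are the curves
\[\big(x,\ w_x,\ w+(b/b')w_\sigma\big),\]
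so it is embedded when $b'/b$ is large. Choose the function $b$ in the proof of Lemma~\ref{route} to have this property on $I_1\cup I_3$, and to vary by a factor of at most $2$ on $I_2$.

Over $I_2$, use the graph of $dG$, where
\[G=\epsilon b(\sigma)\,w_1\big(x+\nu v(\sigma)\big)-\epsilon\nu\int_{\min I_2}^{\sigma}bv',\qquad \epsilon\nu\int_{I_2}bv'=\Phi,\qquad \nu\in2\pi\Z.\]
We make $\epsilon>0$ as small as we like by taking $|\nu|$ large. The three pieces fit together, since additive constants do not affect differentials. On the middle piece,
\[p_x=\epsilon bw_1',\qquad p_\sigma=\epsilon b'w_1+\epsilon\nu bv'\,(w_1'-1).\]
Each slice is the image of a rotated copy of $w_1$ under an invertible fiberwise affine map, so this piece is embedded. Since $|\epsilon\nu b|\le2|\Phi|$ on $I_2$, inequality \eqref{slope} keeps it in the Weinstein neighborhood for small $\epsilon$.

Along the rest of the route, proceed as in Lemma~\ref{route}. The integral of $p_xdx+p_\sigma d\sigma$ across the annulus is now $-\Phi$, and its integral around the annulus is zero. Thus $[s\alpha]$ has changed by $\Phi$ times the class dual to $\Gamma$.

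The slices over $I$ form a loop of embedded circles. This loop is homotopic to the loop of rotations of $w_0$, and after straightening to the rotations of the zero section. The last loop is constant as a loop of submanifolds. So the smooth isotopy class of the surface is unchanged.

Finally, the new zigzag at the negative end has the old sign if the loop formed by the route preserves orientation, and the opposite sign otherwise. In the second case, perform the construction twice along corresponding routes, with $\Phi/2$ each time. This restores the sign. Slide the zigzag back along the knot, restore its size, and append the Lagrangian trace. After straightening, this trace is a trivial cylinder. The result therefore has the original ends and is isotopic to $L$ with compact support. \qed

\subsection{Proof of Corollary~\ref{genusone}}
Let $K_1\subset\R^3$ be a Legendrian knot and $K_2$ a small translate of it in the $z$-direction, with the opposite orientation. Sweeping $K_1$ along a curve in the $(s,z)$-plane, as in the proof of Proposition~\ref{cap}, gives an oriented Lagrangian annulus that caps $K_1\cup K_2$.

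Push a cusp of $K_2$ across a strand of $K_1$ by a Legendrian Reidemeister move. At one of the two new crossings, the strands point in opposite $x$-directions. Immediately to the left of that crossing, replace these two strands by a pair of facing cusps. This produces a knot $\Lambda$, and the standard saddle \cite{EHK} is an oriented Lagrangian pair of pants from $\Lambda$ to the link.

The two branches of the new left cusp cross at once. Such a configuration is a stabilization: a Reidemeister move of type I followed by one of type II turns it into a cusp with a zigzag on one branch. The pair of pants, the Lagrangian trace and the annulus together form an orientable Lagrangian cap of genus one for the stabilized knot $\Lambda$. Theorem~\ref{exact} makes it exact. \qed

\end{document}
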